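# The Kazhdan–Laumon representations of finite reductive groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1988 Kazhdan and Laumon proposed to construct representations $V_w$ of a finite reductive group by gluing perverse sheaves on $G/U$ along Fourier transforms. Their definition rested on a conjecture that turned out to be false. We prove that $V_w$ is nevertheless well defined and finite-dimensional for every Weyl group element $w$, with no monodromicity assumption. We then determine $V_w$ for every character of the torus, including the singular ones. In particular, the cuspidal representations that the construction produces are exactly the generic ones.

## 1. Introduction

Let $G$ be a split connected reductive group over $\mathbb F_q$ with simply connected derived group. There is no restriction on $q$. Let $B=TU$ be a Borel subgroup, $(W,S)$ the Weyl group, and $X=G/U$. We identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$ and fix a nontrivial character $\psi$ of $\mathbb F_q$.

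Kazhdan and Laumon [KL] glued $|W|$ copies of $\mathrm{Perv}(X)$ along the symplectic Fourier–Deligne transforms to get an abelian category $\mathcal A$. Each $w\in W$ defines a twisted Frobenius $\mathrm{Fr}_w^*$ on $\mathcal A$ and a rational maximal torus $T_w\subset G$. A *Weil object* is a pair $(A,\varphi)$ with $\varphi:\mathrm{Fr}_w^*A\xrightarrow{\sim}A$. They proposed to divide the Grothendieck group of Weil objects by the null space of the pairing

$$\langle A,B\rangle=\sum_i(-1)^i\,\mathrm{tr}\big(\mathrm{Fr}_w\mid \mathrm{Ext}^i_{\mathcal A}(A,B)\big).\tag{1}$$

They write the second argument as a Verdier dual, which does not affect the null space. For perverse sheaves on a variety $Z$, this recipe gives the space of functions on $Z(\mathbb F_q)$. For $\mathcal A$ it was expected to give a finite-dimensional representation of $G(\mathbb F_q)\times T_w(\mathbb F_q)$, and so a new construction of the discrete series.

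### Previous results

- To make sense of (1), Kazhdan and Laumon conjectured that $\mathcal A$ has finite cohomological dimension. Bezrukavnikov and Polishchuk [P, Appendix] disproved this for $SL_3$.
- Polishchuk [P] observed that it would suffice for objects of finite projective dimension to generate a localization of the Grothendieck group of $\mathcal A$ and of its twisted versions. He proved the untwisted statement in types $A_1,A_2,A_3,B_2$.
- Morton-Ferguson [MF1] identified the algebra generated by the Fourier transforms inside the algebra of braids and ties. He used this in [MF2] to prove Polishchuk's conjecture for $w=1$. For general $w$ he proved it for the subcategories of monodromic sheaves.
- Braverman and Polishchuk [BP] studied a modified construction, based on a subcategory of monodromic sheaves. They proved that its isotypic pieces are finite-dimensional, and that for *nonsingular* characters $\theta$ they are the Deligne–Lusztig representations.
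- Eteve [E] computed the expected categorical trace of the twisted Frobenius and found the cohomology of a Deligne–Lusztig variety. As he points out, this is a complex, so it cannot be expected to match $V_w$ in general.

To our knowledge, three questions remained open: whether the pairing exists on the whole twisted category, whether the quotient is then finite-dimensional, and what it is at singular characters. We answer all three.

### Results

Let $\mathsf K_w$ be the complexified Grothendieck group of Weil objects, modulo the relations $[A,c\varphi]=c[A,\varphi]$. Define $\mathsf K'_w$ in the same way, with $[A,c\varphi]=c^{-1}[A,\varphi]$. Formula (1) respects these relations in its first and second argument respectively, so imposing them does not change the quotient by the null space.

**Theorem A.** *For every $w$, the space $\mathsf K_w$ is spanned by Weil complexes of finite projective dimension, and $\mathsf K_w'$ by Weil complexes of finite injective dimension. There is a unique bilinear pairing $\mathsf K_w\times\mathsf K'_w\to\mathbb C$ given by (1) whenever $A$ has finite projective dimension or $B$ has finite injective dimension.*

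This is the twisted form of Polishchuk's conjecture with the Tate parameter specialized to $q$, which is the form the construction needs. The *Kazhdan–Laumon representation* $V_w$ is the quotient of $\mathsf K_w$ by the null space. We write $V_{w,\theta}$ for the part on which $T_w(\mathbb F_q)$ acts by the character $\theta$.

A *linear character* of $U$ is a homomorphism $\chi:U\to\mathbb G_a$ that is a linear combination of the simple root coordinates. It is *nondegenerate* if all its coefficients are nonzero. An irreducible representation is *generic* if its restriction to $U(\mathbb F_q)$ contains $\psi\circ\chi$ for some nondegenerate rational $\chi$.

Let $P\supset T_w$ be a rational parabolic subgroup, with Levi subgroup $L\supset T_w$. Let $\gamma_L(\theta)$ be the generic part of the Deligne–Lusztig character $\varepsilon_L\varepsilon_{T_w}R_{T_w}^L(\theta)$, where $\varepsilon=(-1)^{\text{split rank}}$. It is an actual representation of $L(\mathbb F_q)$, and it is irreducible when $L$ has connected centre [DL, Theorem 10.7]. Let $d(P)$ be the split rank of $T_w$ minus the split rank of the centre of $L$.

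**Theorem B.** *The representation $V_w$ is finite-dimensional. For every character $\theta$ of $T_w(\mathbb F_q)$ there is an exact sequence of $G(\mathbb F_q)$-modules*

$$0\to V_{w,\theta}\to\bigoplus_{d(P)=0}\mathrm{Ind}_P^G\gamma_L(\theta)\to\bigoplus_{d(P)=1}\mathrm{Ind}_P^G\gamma_L(\theta)\to\cdots\to\gamma_G(\theta)\to0,$$

*where $P$ runs over all rational parabolic subgroups containing $T_w$. In particular,*

$$[V_{w,\theta}]=\sum_{P\supset T_w}(-1)^{d(P)}\,[\mathrm{Ind}_P^G\gamma_L(\theta)].$$

**Corollary C.**

1. *If $\theta$ is nonsingular, then $V_{w,\theta}=\varepsilon_G\varepsilon_{T_w}R_{T_w}^G(\theta)$.*
2. *If $w$ is elliptic, then $V_{w,\theta}=\gamma_G(\theta)$ for every $\theta$. In particular, $V_{w,1}$ is the Steinberg representation.*
3. *An irreducible representation of $G(\mathbb F_q)$ occurs in some $V_w$ if and only if it contains $\psi\circ\chi$ for some rational linear character $\chi$, possibly degenerate. A cuspidal representation occurs if and only if it is generic.*

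Thus the construction yields every irreducible representation of $GL_n(\mathbb F_q)$ and $SL_n(\mathbb F_q)$. It never yields, for example, the cuspidal unipotent representation of $Sp_4(\mathbb F_q)$.

### Method

For $w\neq1$ the twisted Frobenius permutes the glued copies of $X$ freely, so a Weil object has no trace function. We work instead with powers of Frobenius. These determine the relevant matrix entries only up to roots of unity, and the following observation shows that this is enough.

**(∗)** *A finite sum $\sum\zeta_iq^{a_i}$, with $\zeta_i$ roots of unity and $a_i\in\mathbb Q$, is nonzero if the smallest exponent occurs exactly once.*

Indeed, otherwise $q^{-a}$ would be an algebraic integer for some $a>0$.

Several ingredients have predecessors. Lemma 5 rests on the braids-and-ties relations of [MF1]. The use of opposite faces in §4 is modelled on Polishchuk's functor $\iota$. The Gelfand–Graev functor of §5 takes over the role played in [MF2] by a central monodromic object of Bezrukavnikov and Tolmachov. The use of Whittaker models to study these Fourier transforms goes back to Kazhdan [K].

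## 2. The glued categories

Varieties are over $\overline{\mathbb F}_q$, and $D(Z)$ is the bounded constructible derived category. We write $\int$ for direct image with compact supports and $\psi(f)$ for an Artin–Schreier sheaf. The *constituents* of a complex are the composition factors of its perverse cohomology.

### 2.1. Fourier transforms

For $I\subset S$ let $P_I$ and $L_I$ be the standard parabolic and Levi subgroups, and put $Q_I=[L_I,L_I]U$. For $s\in S$, the fibration $\pi_s:X\to G/Q_s$ is the complement of the zero section $i$ in a rank two bundle $p:\mathbb V_s\to G/Q_s$ with a symplectic form $\omega$. The coroot $\alpha_s^\vee$ acts on the right by dilations.

Let $\kappa:X\to\mathbb V_s$ be the inclusion. Let $\mathrm{Four}$ be the transform with kernel $\psi(\omega)[2](1)$. It is a t-exact involution and preserves weights. Put

$$F_s=\kappa^*\,\mathrm{Four}\,\kappa_!,\qquad \Psi_s=\kappa^*\,\mathrm{Four}\,\kappa_*.$$

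The functor $F_s$ is right t-exact, and $\Psi_s$ is its right adjoint. Both commute with $G$, and both intertwine right translation by $t\in T$ with right translation by $s(t)$. Define $F_y$ and $\Psi_y$ by composing along a reduced word for $y\in W$. We use the following facts from [KL] and [P].

- The functor $F_y$ does not depend on the reduced word. Its kernel $k_y$ is $G$-equivariant, and its restriction to each fibre $X\times\{x\}$ is perverse.
- There are associative maps $F_yF_z\to F_{yz}$, defined over $\mathbb F_q$ on the level of kernels. They are isomorphisms when lengths add. The map $F_s^2\to\mathrm{id}$ is induced by $\kappa_!\kappa^*\to\mathrm{id}$.

### 2.2. Faces

A *face* is a coset $\sigma=W_Iy$. Faces correspond to the cones of the Coxeter fan in $\mathfrak a=X_*(T)\otimes\mathbb R$. Here $z\in W$ labels the chamber $z^{-1}C_0$, with $C_0$ the dominant chamber, and $\sigma$ is the set of chambers around its cone.

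An object of $\mathcal A_\sigma$ is a family of perverse sheaves $(A_z)_{z\in\sigma}$ with associative and unital structure maps $F_uA_z\to A_{uz}$ for $u\in W_I$. By definition $\mathcal A=\mathcal A_W$.

We also need a derived version. Let $G\times T$ act on $\sigma\times X$ by $(g,t)(z,x)=(z,gx\,z(t))$. The kernels $k_{zy^{-1}}$ form an equivariant kernel $\mathbb A$ on the fibre square of $\sigma\times X$ over $G/Q_I$, and $\mathbb A$ is an algebra in the homotopy category. With the t-structure normalized on a fibre, $\mathbb A$ is perverse and its convolution powers lie in degrees $\le0$. Hence the spaces $\mathrm{Map}(\mathbb A^{*n},\mathbb A)$ are discrete, and $\mathbb A$ lifts uniquely to an algebra in the monoidal $\infty$-category of equivariant kernels.

Let $\mathcal D_\sigma$ be the category of $\mathbb A$-modules in $D(\sigma\times X)$. It has a t-structure with heart $\mathcal A_\sigma$. The functor $E\mapsto E_y$ has a left adjoint $j_{y!}$ and a right adjoint $j_{y*}$, with

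$$(j_{y!}K)_z=F_{zy^{-1}}K,\qquad (j_{y*}K)_z=\Psi_{zy^{-1}}K.$$

We call the objects $j_{y!}K$ *free* and the objects $j_{y*}K$ *cofree*. Modules over a monad are comodules over its right adjoint. So Verdier duality identifies $\mathcal D_\sigma^{\mathrm{op}}$ with the category built from the transposed kernels, that is, from $\psi^{-1}$. It exchanges free and cofree objects.

Since $\mathbb A$ is equivariant and lives over $G/Q_I$, the following operations are defined on $\mathcal D_\sigma$. Given a variety $Z$, a map $h:Z\to G\times T$, a complex $N$ on $Z\times G/Q_I$ and an object $E\in\mathcal D_\sigma$, there is an exact functor

$$\Phi:D(Z)\to\mathcal D_\sigma,\qquad \Phi(M)=\int_{a\in Z}M(a)\otimes h(a)_*(N_a\otimes E).\tag{2}$$

For faces $\sigma=W_Iy_0\subset\tau$, every $z\in\tau$ is uniquely $z=uy$ with $y\in\sigma$ and $u$ minimal in $uW_I$. We call $y$ the *gate* of $z$ in $\sigma$.

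**Lemma 1.**

(a) *Let $K$ be perverse on an affine locally closed subvariety $Z\subset X$. Then $F_y$ of its $!$-extension and $\Psi_y$ of its $*$-extension are perverse.*

(b) *For $A,B\in\mathcal A_\sigma$ we have $\mathrm{Ext}^n_{\mathcal A_\sigma}(A,B)=\mathrm{Hom}_{\mathcal D_\sigma}(A,B[n])$.*

(c) *Restriction $\mathcal D_\tau\to\mathcal D_\sigma$ has adjoints $j_{\sigma!}$ and $j_{\sigma*}$. For $z=uy$ as above, $(j_{\sigma!}E)_z=F_uE_y$ and $(j_{\sigma*}E)_z=\Psi_uE_y$.*

*Proof.* (a) By equivariance, $k_y\otimes K$ is locally over $Z$ an external product of perverse sheaves. The projection $X\times Z\to X$ is affine, so its $!$-image lies in degrees $\ge0$. It lies in degrees $\le0$ because $F_y$ is right t-exact. The second statement is dual.

(b) By [BBD, 3.1.16], it suffices to kill any class in $\mathrm{Hom}(A,B[n])$, $n>0$, by an epimorphism onto $A$. Cover $X$ by affine open sets $X_a$. By Beilinson's theorem [Be], the restriction of the class to the $y$-th copy of $X_a$ is killed by an epimorphism $K_{a,y}\to A_y|_{X_a}$. Extend $K_{a,y}$ by zero, apply $j_{y!}$, and sum over $a$ and $y$. By (a), this gives the required object of $\mathcal A_\sigma$.

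(c) The adjoints exist after ind-completion, and the stated formulas show that they preserve constructibility. Since $F_{uv}=F_uF_v$ for $v\in W_I$, the first formula holds for free objects, and hence for all objects. Similarly $(j_{z!}K)|_\sigma=j_{y!}F_{u^{-1}}K$, which gives the second formula by adjunction. ∎

By (b) and adjunction, free objects have finite projective dimension and cofree objects have finite injective dimension.

### 2.3. Simple objects

For a simple perverse sheaf $K$ on $X$, put $s\cdot K=\kappa^*\mathrm{Four}(\kappa_{!*}K)$. This vanishes exactly when $K$ is *$s$-constant*, meaning pulled back along $\pi_s$. Otherwise it is simple, and $s\cdot(s\cdot K)=K$. The next lemma is essentially in [P].

**Lemma 2.** *For $y\in\tau=W_Jy$, the map $A\mapsto A_y$ is a bijection from the simple objects of $\mathcal A_\tau$ with $A_y\ne0$ to the simple perverse sheaves on $X$. For such $A$:*

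- *$A_{sy}=s\cdot A_y$ for $s\in J$;*
- *the restriction of $A$ to a subface is simple or zero;*
- *the support $\operatorname{supp}A=\{z:A_z\ne0\}$ is a convex set of chambers.*

*Proof.* The inverse bijection sends $K$ to the image of $H^0j_{y!}K\to H^0j_{y*}K$ [P, §1.3]. Its $sy$-component is $s\cdot K$. Since $A_y$ generates $A$, every map $H^0F_{zy^{-1}}A_y\to A_z$ is surjective. This gives the second statement. The same map factors through $H^0F_{zx^{-1}}A_x$ for each $x$ on a minimal gallery from $y$ to $z$, which gives the third. ∎

Call $A$ *degenerate* if $\operatorname{supp}A\ne\tau$. Regard $\tau$ as the set of chambers of the arrangement of walls containing its cone. A convex set of chambers is an intersection of half-spaces. So the interior $\Omega(A)$ of the union of the closed chambers in $\operatorname{supp}A$ is an open convex cone. It contains the cone of a subface $\sigma$ if and only if $\sigma\subset\operatorname{supp}A$.

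### 2.4. Frobenius

Fix $w$, and call a face $\sigma$ *stable* if $\sigma w=\sigma$. Equivalently, its cone lies in $\mathfrak a^w$. For stable $\sigma$ put $(\mathrm{Fr}_w^*E)_z=\mathrm{Fr}^*E_{zw}$. This is compatible with the usual Frobenius on $G$ and with the Frobenius $w^{-1}\mathrm{Fr}$ on $T$. The latter defines $T_w$.

Stable faces correspond bijectively to rational parabolic subgroups $P\supset T_w$. Under this bijection, $d(P)$ is the codimension of the cone in $\mathfrak a^w$.

For stable $\sigma$, define $\mathsf K(\sigma)$ and $\mathsf K'(\sigma)$ as in §1. The class of a Weil complex is the alternating sum of the classes of its cohomology. In (1), Frobenius acts by $f\mapsto(\mathrm{Fr}_w^*)^{-1}(\varphi_B^{-1}f\varphi_A)$.

Call a simple object *fixed* if $\mathrm{Fr}_w^*A\cong A$. A simple Weil object whose underlying object has length $m>1$ is unchanged when $\varphi$ is multiplied by an $m$-th root of unity, so its class is zero. Hence the fixed simple objects, each with one chosen Weil structure, form a basis of $\mathsf K(\sigma)$. Let $\mathsf K^{\deg}(\sigma)$ be the span of the degenerate ones.

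A *germ* is a perverse sheaf, or an object of $\mathcal A_\sigma$, with an ordinary Weil structure over some $\mathbb F_{q^n}$, taken up to enlarging the field. Simple germs are geometrically simple. For $c\in\mathbb C^\times$, let $K^{(c)}$ be $K$ with its Frobenius over $\mathbb F_{q^n}$ multiplied by $c^n$. Thus $K(-1)=K^{(q)}$. For simple $K$, we have $K^{(c)}\cong K$ if and only if $c$ is a root of unity.

A Weil object $(A,\varphi)$ defines a germ, since $\mathrm{Fr}_w^n=\mathrm{Fr}^n$ when $w^n=1$. The germ of $(A,c\varphi)$ is $A^{(c)}$. By Lafforgue's theorem [La; De], every simple germ has a twist that is pure of weight $0$. By Lemma 2, all nonzero components of a simple glued germ have the same weight.

## 3. A finiteness lemma

For a simple perverse sheaf $K$ on $X$, let $\Lambda(K)\subset X_*(T)$ be the group of cocharacters for whose right action $K$ is equivariant. Constituents of equivariant complexes are equivariant. So the lattices of all constituents of $F_sK$ and $\Psi_sK$ contain $s\Lambda(K)$, and $\Lambda(s\cdot K)=s\Lambda(K)$ when $s\cdot K\ne0$.

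For a simple glued object, $\Lambda(A)=z^{-1}\Lambda(A_z)$ is therefore independent of $z\in\operatorname{supp}A$. Suppose a functor commutes with $T$ up to $y\in W$. We call a constituent of the image of $K$ *deeper* if its lattice strictly contains $y\Lambda(K)$. Sublattices of $X_*(T)$ satisfy the ascending chain condition, so we can argue by descending induction on lattices.

**Lemma 3.** *Let $\Lambda=\Lambda(K)$, and let $T_{\rm ad}$ be the adjoint torus of $L_I$. The group*

$$W_K=\{y\in W_I:(1-y)X_*(T_{\rm ad})\subset\Lambda\}$$

*is generated by the reflections in the roots $\alpha$ of $L_I$ with $\alpha^\vee\in\Lambda$.*

*Proof.* The finite kernel $H$ of $\Lambda\otimes\mathbb G_m\to T$ acts on $K$ by a character of $\pi_0(H)$. Equivariance descends to the quotient of $\Lambda\otimes\mathbb G_m$ by the kernel of this character. By the definition of $\Lambda$, that kernel is trivial. So $H$ is cyclic, and $X_*(T)/\Lambda$ has cyclic torsion.

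Hence $X_*(T)/\Lambda$ embeds in $\mathbb C^\times$. Restrict such an embedding to the coroot lattice of $L_I$ and extend it to a homomorphism $\xi:X_*(T_{\rm ad})\to\mathbb C^\times$. Then $W_K$ is the stabilizer of $\xi$, which is an element of the maximal torus of a simply connected complex group. By Steinberg's theorem [St], this stabilizer is generated by the reflections $s_\alpha$ with $\xi(\alpha^\vee)=1$. ∎

**Lemma 4.** *Let $K$ be a simple germ on $X$, pure of weight $m$. Let $s\in S$ and $\alpha=\alpha_s$.*

(a) *Apart from one copy of $s\cdot K$, all constituents of $F_sK$ and $\Psi_sK$ are $s$-constant. For $\Psi_sK$ these have weights $>m$.*

(b) *If $\alpha^\vee\notin\Lambda(K)$, then $s\cdot K\neq0$ and the $s$-constant constituents are deeper.*

(c) *Suppose $\alpha^\vee\in\Lambda(K)$. If $K$ is $s$-constant, then $\Psi_sK=K[-1](-1)$. Otherwise $s\cdot K\cong K$ as germs, and there is a triangle $K\to\Psi_sK\to M[1]$ with $M$ an $s$-constant pure complex of weight $m$.*

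(d) *All constituents of the cone of the counit $F_s\Psi_sK\to K$ are deeper.*

*Proof.* Put $\bar K=\kappa_{!*}K$. The triangle $\bar K\to\kappa_*K\to i_*i^!\bar K[1]$ gives a triangle

$$s\cdot K\to\Psi_sK\to M[1],\qquad M=\pi_s^*i^!\bar K[2](1).$$

The complex $M$ has weights $\ge m$ and lies in perverse degrees $\ge1$. This and the dual triangle prove (a). Part (b) follows because $s$-constant sheaves are $\alpha^\vee$-equivariant.

In (c), the $s$-constant case follows from the formula for $M$. In general, equivariance under dilations gives $i^!\bar K=p_!\bar K$. This has weights $\le m$, so $M$ is pure. For a dilation-invariant function $f$ on a punctured plane over $\mathbb F_{q^n}$, summing line by line gives

$$F_sf=f-q^{-n}\sum_{\ell\in\mathbb P^1(\mathbb F_{q^n})}f(\ell).$$

Trace functions determine classes in the Grothendieck group. So $[F_sK]-[K]$ is a combination of $s$-constant germs. Together with (a), this gives $s\cdot K\cong K$ when $K$ is not $s$-constant.

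The cone in (d) is $\pi_s^*p_!\kappa_*K$, up to shift and twist. If $\alpha^\vee\notin\Lambda(K)$, its constituents are deeper. If $\alpha^\vee\in\Lambda(K)$, it vanishes, because $p_!\kappa_*K=i^!\kappa_*K=0$. ∎

For simple germs, write $K\to K'$ if $K'$ is a constituent of some $\Psi_sK$ and is not deeper. Say that $K'$ is *reachable* from $K$ if a chain of such arrows leads from $K$ to $K'$.

**Lemma 5.** *Only finitely many germs are reachable from a given simple germ $K$, up to Tate twist. If $K^{(c)}$ is reachable from $K$, then $c=\zeta q^a$ with $\zeta$ a root of unity and $a\in\mathbb Q$.*

*Proof.* We may assume that $K$ has weight $0$. Let $\mathsf M$ be the free abelian group on the simple germs of integral weight whose lattice lies in the orbit $W\Lambda(K)$. Let $\mathbf q$ denote the twist $(-1)$. Applying $\Psi_s$ and discarding deeper constituents defines operators $f_s$ on $\mathsf M$, and these satisfy the braid relations.

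By Lemma 4, $f_s^2=1$ on the span of the germs with $\alpha_s^\vee\notin\Lambda$, and $(f_s-1)(f_s+\mathbf q)=0$ on the span of the others. Each $f_y[K]$ involves only one lattice. Hence

$$\mathsf N=\sum_{y\in W}\mathbb Z[\mathbf q^{\pm1}]\,f_y[K]$$

is stable under every $f_s$. It is also stable under the operator $b_s$ that equals $f_s$ on germs with $\alpha_s^\vee\notin\Lambda$ and $1-f_s$ on the others.

Use the basis $(-1)^{\mathrm{wt}K'}[K']$ of $\mathsf M$. In Lemma 4(c), $H^iM$ is pure of weight $m+i$. So $b_s$ has nonnegative entries in this basis, and every arrow between distinct germs gives a positive entry of some $b_s$. No cancellation can occur, so every reachable germ appears in an element $b_{s_1}\cdots b_{s_n}[K]$ of $\mathsf N$. The module $\mathsf N$ involves only finitely many germs up to Tate twist, which proves the first claim.

If $K^{(c)}$ is reachable, then so are all $K^{(c^n)}$ with $n\ge1$. Two of them differ by a Tate twist, which proves the second claim. ∎

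## 4. Degenerate objects

**Proposition 6.** *For every stable face $\tau$,*

$$\mathsf K^{\deg}(\tau)\subset\mathsf K^{\rm ind}:=\sum_{\sigma\subsetneq\tau\ \rm stable}j_{\sigma!}\mathsf K(\sigma).$$

*Proof.* Fix a lattice $\Lambda$. By induction, assume that $\mathsf K^{\rm ind}$ contains the classes of all degenerate fixed simple objects whose lattice strictly contains $\Lambda$.

For each degenerate fixed simple $A$ with lattice $\Lambda$, choose a Weil structure $\varphi_A$ of weight $0$. The convex cone $\Omega(A)$ is $w$-stable, so it meets $\mathfrak a^w$. We can therefore choose a stable face $\sigma\subset\operatorname{supp}A$, and $\sigma\neq\tau$. Put

$$E=E(A)=j_{\sigma*}(A|_\sigma).$$

This is a Weil complex, and the lattices of all its constituents contain $\Lambda$.

*Step 1: $[E]\in\mathsf K^{\rm ind}$.* Write $\tau=W_Jy_0$, and let $w_J$ be the longest element of $W_J$. The opposite face $\sigma'=w_J\sigma$ is stable and proper. Consider the counit $j_{\sigma'!}(E|_{\sigma'})\to E$.

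Its $z$-component is the composite of the structure maps along a minimal gallery from the gate of $z$ in $\sigma'$ to $z$. Each step $x\to sx$ of this gallery crosses a wall that does not contain the cone of $\sigma'$. Such a wall separates $\sigma'$ from $\sigma$. So $x$ and $sx$ have the same gate in $\sigma$, and $sx$ is nearer to it. By Lemma 1(c), $E_x=\Psi_sE_{sx}$, and the structure map $F_sE_x\to E_{sx}$ is the counit.

By Lemma 4(d), all constituents of the cone of $j_{\sigma'!}(E|_{\sigma'})\to E$ have lattices strictly containing $\Lambda$. They vanish on $\sigma'$, so they are degenerate. Step 1 now follows from the induction hypothesis.

*Step 2: the constituents of $E$.* Since $E|_\sigma=A|_\sigma$, the Weil object $(A,\varphi_A)$ occurs exactly once. Every other constituent $A'$ vanishes on $\sigma$, and so is degenerate.

Choose $z\in\operatorname{supp}A'$, and write $z=uy$ with $y$ its gate in $\sigma$. Then $A'_z$ is a constituent of $\Psi_uA_y$. By Lemmas 2 and 4(a), the only possible constituent of $\Psi_uA_y$ of weight $\le0$ is $A_z$. But $A'_z\cong A_z$ would force $A'\cong A$. So $A'$ has positive weight.

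If moreover $\Lambda(A')=\Lambda$, then $A'_z$ is reachable from $A_y$. Supports are connected, so every nonzero component of $A'$ is reachable from every nonzero component of $A$.

*Step 3: inversion.* For each composition factor $(A',c\varphi_{A'})$ of the cohomology of $E(A)$ with $A'$ fixed and of lattice $\Lambda$, other than $A$ itself, draw an edge from $A$ to $A'$ labelled $c$. By Step 2, $|c|>1$. By Lemma 5, the paths starting at a given object visit only finitely many objects $A_1,\dots,A_n$. By Step 1 and the induction hypothesis,

$$[A_i]+\sum_jN_{ij}[A_j]\in\mathsf K^{\rm ind},$$

where $N_{ij}$ is a signed sum of the labels of the edges from $A_i$ to $A_j$.

Let $c$ be the product of the labels along a cycle through $A_i$. Then each nonzero component of $A_i^{(c)}$ is reachable from the same component of $A_i$. By Lemma 5, $c=\zeta q^a$, and $a>0$ because $|c|>1$.

Expanding the determinant expresses $\det(1+N)$ as $1$ plus a signed sum of products of such numbers $c$. It is nonzero by (∗). Hence every $[A_i]$ lies in $\mathsf K^{\rm ind}$. ∎

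## 5. The Gelfand–Graev functor and Theorem A

Let $\sigma=W_Iy_0$. Let $\mathcal Z$ be the variety of pairs $\eta=(B',\chi')$, where $B'$ is a Borel subgroup of $G$ and $\chi'$ is a linear character of its unipotent radical $U'$ whose nonzero coefficients are exactly those indexed by $I$. Let $X_\eta$ be the fibre of $X\to G/P_I$ over the parabolic subgroup of type $I$ containing $B'$. For $E\in\mathcal D_\sigma$, use (2) to define

$$E^\eta=\int_{u\in U'}\psi(\chi'(u))\,u_*(E|_{X_\eta}),\qquad \Gamma E=\int_{\eta\in\mathcal Z}E^\eta.\tag{3}$$

The same formulas define $\Gamma$ on $D(X)$, and $(\Gamma E)_z=\Gamma(E_z)$. If $\sigma$ is stable, then $\Gamma$ commutes with $\mathrm{Fr}_w^*$.

**Lemma 7.** *The object $\Gamma E$ is free.*

*Proof.* We use the following fact. If two Borel subgroups are not opposite, then their unipotent radicals share a simple root subgroup of the first.

Let $s\in I$. Each parabolic subgroup of type $s$ in $L_I$ contains a Borel subgroup that is not opposite to a given one. So the stabilizer in $U'$ of any point of $\pi_s(X_\eta)$ contains a root subgroup on which $\chi'$ is nontrivial. The equivariant complex $\pi_{s!}E^\eta_z$ therefore vanishes, and so does $\pi_{s!}\Gamma E_z$.

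The cone of $F_s^2K\to K$ is $\pi_s^*\pi_{s!}K$, up to shift and twist. So for the structure maps $a_z:F_s\Gamma E_z\to\Gamma E_{sz}$, all composites $a_{sz}\circ F_s(a_z)$ are isomorphisms. It follows that $F_s(a_z)$ has both a left and a right inverse. Hence every $a_z$ is an isomorphism, and $j_{z!}\Gamma E_z\to\Gamma E$ is an isomorphism. ∎

**Proposition 8.** *Let $A$ be a nondegenerate simple germ in $\mathcal A_\sigma$. Every constituent of $\Gamma A$ is degenerate, or deeper, or a Tate twist $A(-n)$. Constituents of the last kind exist, and the smallest $n$ occurs exactly once.*

*Proof.* Fix $z\in\sigma$ and put $K=A_z$ and $\Lambda=\Lambda(K)$. Call a simple sheaf *degenerate* if it is a component of a degenerate simple object of $\mathcal A_\sigma$. By Lemma 2, it suffices to prove the corresponding statement for $\Gamma K$.

We regard $K$ as a sheaf on $G$. In this proof, $B$, $U$, $U^-$ and $T_{\rm ad}$ refer to $L_I$. We put $N=\dim U$ and $\langle n\rangle=[-2n](-n)$. Let $x_s$ be the simple root subgroups and $\dot s$ the image of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Let $\chi_0$ be the sum of the negative simple root coordinates on $U^-$.

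*Step 1: a filtration.* Up to a fixed shift and Tate twist,

$$(\Gamma K)(g)=\int_{(B',\chi')}\int_{u\in U'}\psi(\chi'(u))\,K(gu),$$

where now $B'$ is a Borel subgroup of $L_I$ and $\chi'$ is nondegenerate. By the fact used in Lemma 7, the inner integral vanishes unless $B'$ is opposite to $B$. The remaining pairs form a torsor under $U\rtimes T_{\rm ad}$. Hence

$$(\Gamma K)(g)=\int_{n\in U}\int_{t\in T_{\rm ad}}\int_{u\in U^-}\psi(\chi_0(u))\,K(g\,n\,tut^{-1}).$$

Stratify $U^-$ by the Bruhat cells $ByB$, $y\in W_I$. This exhibits $\Gamma K$ as an iterated extension of complexes $\Gamma_yK$. Put

$$(R_yK)(g)=\int_{n\in U/(U\cap yUy^{-1})}K(gn\dot y),\qquad (\mathrm{Av}_yK)(g)=\int_{t\in T_{\rm ad}}K\big(g\,y^{-1}(t)t^{-1}\big).$$

Here $y^{-1}(t)t^{-1}$ is a commutator, so it is a well-defined element of $T$. Writing $u\in U\dot yt'U$ and changing the variable $n$ gives

$$\Gamma_yK=\int_{t'\in T}\mathrm{Kl}_y(t')\,R_y\big((\mathrm{Av}_yK)(\cdot\,t')\big)\langle N-\ell(y)\rangle,$$

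where $\mathrm{Kl}_y(t')=\int_{U^-\cap U\dot yt'U}\psi(\chi_0)$.

*Step 2: the complex $\mathrm{Kl}_y$.* Let $\mathcal W$ be $\psi(\chi_0)$ on $U^-U/U$, extended by zero to $L_I/U$. Then $\mathrm{Kl}_y(t')=R_y(\mathcal W(\cdot\,t'))(1)$.

Any $(U^-,\chi_0)$-equivariant complex $\mathcal W'$ on $L_I/U$ vanishes off the big cell. For $a\ne0$ and $b=\alpha_s(t)^{-1}a^{-1}$, a computation in $SL_2$ gives

$$t\,x_s(a)\dot s\,U=x_{-s}(b)\,s(t)\,\alpha_s^\vee(-b^{-1})\,U.$$

Therefore

$$(R_s\mathcal W')(t)=\int_{b\in\mathbb G_m}\psi(b)\,\mathcal W'\big(s(t)\alpha_s^\vee(-b^{-1})\big).$$

Take a reduced word $y=s_1\cdots s_l$ and put $\beta_i=s_l\cdots s_{i+1}\alpha_{s_i}$. Iterating the last formula shows that $\mathrm{Kl}_y$ is the $!$-image of $\psi(b_1+\dots+b_l)$ under $b\mapsto\prod_i\beta_i^\vee(-b_i)$. Consequently

$$\Gamma_yK=F^\circ_{s_1}\cdots F^\circ_{s_l}\,\mathrm{Av}_yK\,\langle N-l\rangle,\tag{4}$$

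where

$$(F_s^\circ K)(g)=\int_{a\in\mathbb G_a,\ b\in\mathbb G_m}\psi(b)\,K\big(g\,x_s(a)\dot s\,\alpha_s^\vee(-b)\big).$$

The kernel of $F_s^\circ$ is $\psi(\omega)$ restricted to the locus $\omega\ne0$. So for any $K'$ there is a triangle

$$F_s^\circ K'\to F_sK'\langle1\rangle\to\int_{c\in\mathbb G_m}K'(\cdot\,\alpha_s^\vee(c)).\tag{5}$$

*Step 3: the relevant $y$.* By (4), the lattices of all constituents of $\Gamma_yK$ contain

$$y\Lambda+(1-y)X_*(T_{\rm ad})=\Lambda+(1-y)X_*(T_{\rm ad}).$$

If $y\notin W_K$, these constituents are therefore all deeper.

If $y\in W_K$, then $\mathrm{Av}_yK=K\otimes R\Gamma_c(T_{\rm ad})$. By Lemma 2, the rule $K'\mapsto s\cdot K'$ defines an action of $W_I$ on nondegenerate simple germs. By Lemma 4(c) and conjugation, every reflection $s_\alpha$ with $\alpha^\vee\in\Lambda$ fixes $K$. So $y\cdot K\cong K$ by Lemma 3.

*Step 4: the twists.* Call a constituent *negligible* if it is degenerate or deeper. Each $F_s^\circ$ sends negligible sheaves to complexes with negligible constituents. For deeper sheaves this is clear. For degenerate ones it follows from (5), because $F_s$ preserves degeneracy by Lemma 4(a), and averaging a glued object over a torus preserves the vanishing of a component.

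Now let $K'$ be a component of $A$. If $\alpha_s^\vee\notin\Lambda(K')$, the third term of (5) is deeper. So $F_s^\circ K'$ has exactly one non-negligible constituent, namely $(s\cdot K')(-1)$.

If $\alpha_s^\vee\in\Lambda(K')$, then $F_s^\circ K'=R_sK'[-1]$, since $R\Gamma_c(\mathbb G_m,\psi)=\mathbb C[-1]$. The functor $R_s$ integrates over a projective line minus a point, so there is a triangle $R_sK'\to M\to K'$ with $M$ $s$-constant. Again there is exactly one non-negligible constituent. It is $K'=s\cdot K'$, with no twist.

In (4), the second case occurs once for each $i$ with $\beta_i^\vee\in\Lambda$. The number of such $i$ is the length $\ell_K(y)$ of $y$ in the reflection group $W_K$. So for $y\in W_K$, the non-negligible constituents of $\Gamma_yK$ are those of

$$K\otimes H_c^*(T_{\rm ad})\big(\ell_K(y)-N\big).$$

The constituents of $H_c^*(T_{\rm ad})$ are twists $\mathbb C(-i)$ with $i\ge0$, and $i=0$ occurs once. The function $\ell_K$ has a unique maximum on $W_K$. So the smallest twist occurs exactly once among all the $\Gamma_yK$. It cannot cancel in the long exact sequences, and so it occurs exactly once in $\Gamma K$. ∎

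**Proof of Theorem A.** Let $\tau$ be stable, and let $A\in\mathcal A_\tau$ be fixed, simple and nondegenerate. A composition factor $(A,c\varphi)$ whose germ is $A(-n)$ has $c=\zeta q^n$ for a root of unity $\zeta$. By Proposition 8 and (∗), $[\Gamma A]$ is a nonzero multiple of $[A]$ plus degenerate and deeper terms. Induction on lattices gives

$$\mathsf K(\tau)=\Gamma\mathsf K(\tau)+\mathsf K^{\deg}(\tau).\tag{6}$$

Proposition 6 and induction on $|\tau|$ then give

$$\mathsf K(\tau)=\sum_{\sigma\subset\tau\ \rm stable}j_{\sigma!}\,\Gamma\mathsf K(\sigma).\tag{7}$$

By Lemma 7, $\mathsf K(\tau)$ is spanned by free Weil complexes. By duality, $\mathsf K'(\tau)$ is spanned by cofree ones.

If $E$ is free, (1) defines a linear form $\langle E,-\rangle$ on $\mathsf K'(\tau)$. If $B$ is cofree, it defines a linear form $\langle-,B\rangle$ on $\mathsf K(\tau)$. Suppose $\sum c_i[E_i]=0$ with each $E_i$ free. Then $\sum c_i\langle E_i,-\rangle$ vanishes on cofree classes, and hence everywhere. So the pairing exists and is unique.

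Individual Ext groups are finite-dimensional, by Positselski's theorem in [P]. So for any $E$ of finite projective dimension, (1) defines a linear form on $\mathsf K'(\tau)$. This form agrees with our pairing on cofree classes, and hence everywhere. The same argument applies to $B$ of finite injective dimension. ∎

Let $V(\sigma)$ be $\mathsf K(\sigma)$ modulo the null space, so that $V(W)=V_w$. A class is null exactly when it pairs to zero with all cofree Weil complexes. By adjunction,

$$\langle j_{\sigma!}a,b\rangle=\langle a,b|_\sigma\rangle,\qquad\langle a|_\sigma,b\rangle=\langle a,j_{\sigma*}b\rangle.$$

Hence $j_{\sigma!}$ and restriction descend to the spaces $V$. Let $V^{\rm gen}(\sigma)$ be the quotient of $V(\sigma)$ by the image of $\mathsf K^{\deg}(\sigma)$. We write $V_G^{\rm gen}$ for $V^{\rm gen}(W)$.

## 6. Whittaker vectors

**Lemma 9.** *Suppose the data in (2) are defined over $\mathbb F_q$ and $E$ is a Weil complex. For every Weil complex $M$ on $Z$, the following holds in $V(\sigma)$:*

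$$[\Phi(M)]=\sum_{a\in Z(\mathbb F_q)}\mathrm{tr}(\mathrm{Fr}\mid M_a)\,[\Phi(\delta_a)].$$

*Proof.* Let $B=j_{y*}K$ be a cofree Weil complex. The functor $M\mapsto\Phi(M)_y$ is an integral transform, so it has a right adjoint. Hence $\mathrm{Hom}(\Phi(M),B)=\mathrm{Hom}(M,C)$ for some $C\in D(Z)$. The functor $\Phi$ commutes with Frobenius, so by Yoneda's lemma $C$ has a Weil structure for which this identification respects Frobenius.

The space $R\mathrm{Hom}(M,C)$ is dual to $R\Gamma_c(Z,M\otimes\mathbb DC)$. Grothendieck's trace formula gives

$$\langle\Phi(M),B\rangle=\sum_{a\in Z(\mathbb F_q)}\mathrm{tr}(\mathrm{Fr}\mid M_a)\,\mathrm{tr}(\mathrm{Fr}\mid(\mathbb DC)_a).$$

Taking $M=\delta_a$ identifies the last factor with $\langle\Phi(\delta_a),B\rangle$. ∎

In particular, convolution with a Weil complex on $G\times T_w$ acts on $V(\sigma)$ through its trace function.

**Lemma 10.** *Let $\sigma$ correspond to $P\supset T_w$, with Levi subgroup $L$. Then $V^{\rm gen}(\sigma)\cong\mathrm{Ind}_P^GV_L^{\rm gen}$, compatibly with the action of $T_w(\mathbb F_q)$.*

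*Proof.* The algebra $\mathbb A$ lives over $Y=G/P_I$. So each $x\in Y(\mathbb F_q)$ has its own glued category of sheaves on the fibre, with numerical quotient $V_x$. Over the base point, this is the glued category of $L_I$, and the unipotent radical of $P_I$ acts trivially on it.

Let $i_x$ be extension by zero from the fibre. Since $\mathrm{Hom}(i_xA,j_{y*}K)=\mathrm{Hom}(A,j_{y*}i_x^!K)$, it induces a map $V_x\to V(\sigma)$. The sum $\bigoplus_xV_x\to V(\sigma)$ is injective, because $i_x$ is fully faithful and preserves cofree objects, and different fibres are orthogonal. It is surjective by Lemma 9 with $Z=Y$, which gives $[E]=\sum_x[i_xi_x^*E]$.

Both $i_x$ and $i_x^*$ preserve the vanishing of a component, so the degenerate parts correspond. Finally, $G(\mathbb F_q)$ permutes the fibres transitively. ∎

Fix a rational linear character $\chi$ of $U$ and a character $\theta$ of $T_w(\mathbb F_q)$. Put $H=U\times T_w$. Let $e=e_{\chi,\theta}$ be the idempotent of the character $(\psi\circ\chi)\otimes\theta$ of $H(\mathbb F_q)$. Let $\mathcal L$ be the rank one character sheaf on $H$ whose trace function is the inverse of this character.

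Let $\Sigma_{\chi,\theta}(\sigma)$ be the set of fixed simple objects of $\mathcal A_\sigma$ whose components are $(H,\mathcal L)$-equivariant. It is finite, because the $H$-orbits on $X$ are the Bruhat cells and their stabilizers are connected and unipotent.

**Proposition 11.**

(a) *The subspaces $e_{\chi,\theta}V(\sigma)$ generate $V(\sigma)$ as a $G(\mathbb F_q)$-module. For $V_G^{\rm gen}$, the nondegenerate $\chi$ suffice.*

(b) *The classes of the objects in $\Sigma_{\chi,\theta}(\sigma)$ form a basis of $e_{\chi,\theta}V(\sigma)$.*

*In particular, $V(\sigma)$ is finite-dimensional.*

*Proof.* (a) Applying Lemma 9 to (3) gives

$$[\Gamma E]=\sum_{\eta\in\mathcal Z(\mathbb F_q)}\ \sum_{u\in U'(\mathbb F_q)}\psi(\chi'(u))\,u[E|_{X_\eta}].$$

Each inner sum is an eigenvector for a conjugate of $U(\mathbb F_q)$, with a linear character. The first claim now follows from (7), and the second from (6).

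(b) By Lemma 9, $e[E]$ is a nonzero multiple of $[\mathcal L*E]$, and the constituents of $\mathcal L*E$ are equivariant. Conversely, $e[A]=[A]$ for equivariant $A$. Indeed, an equivariant structure on a perverse sheaf is unique, so it is compatible with the structure maps and with $\varphi$. Thus the stated classes span $eV(\sigma)$.

To prove independence we construct a dual family. Let $A\in\Sigma_{\chi,\theta}(\sigma)$ and $y\in\operatorname{supp}A$. Let $\mathcal P$ be the category of $(H,\mathcal L)$-equivariant perverse sheaves on the $y$-th copy of $X$. The orbits are affine, and the equivariant derived category of each orbit is either zero or that of a point. By the formalism of [BGS, §§3.2–3.3]:

- $A_y$ has an injective hull $J$ in $\mathcal P$;
- $J$ is filtered by $*$-extensions of perverse sheaves from orbits;
- for $K\in\mathcal P$ and $n>0$, every map $K\to J[n]$ in the equivariant derived category is zero.

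Forgetting equivariance and then applying the left adjoint sends $K$ to a complex with cohomology $K\otimes H_n(T)$ in degree $-n$. Hence there is a canonical isomorphism

$$\mathrm{Hom}_{D(X)}(K,J[n])=\mathrm{Hom}(K,J)\otimes H^n(T).\tag{8}$$

By Lemma 1(a), $Q=j_{y*}J$ lies in $\mathcal A_\sigma$. By adjunction and Lemma 2, it is the injective hull of $A$ in the category of equivariant objects of $\mathcal A_\sigma$. The functor $\mathrm{Fr}_w^*$ preserves this category and fixes $A$. So $\mathrm{Fr}_w^*Q\cong Q$, and we may regard $Q$ as a cofree Weil object.

By (8), $\langle A',Q\rangle=0$ for every other $A'\in\Sigma_{\chi,\theta}(\sigma)$. Taking a power of Frobenius in (8) shows that the eigenvalues of $\mathrm{Fr}_w$ on $\mathrm{Ext}^n(A,Q)$ have the form $c\,\zeta q^{-n}$, with $c\ne0$ independent of $n$ and $\zeta$ a root of unity. The top group, $n=\dim T$, is one-dimensional. So $\langle A,Q\rangle\ne0$ by (∗). ∎

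We record a consequence. Convolution with $\mathcal L$ preserves the vanishing of a component. So for a subface $\sigma\subset\tau$, the idempotent $e$ maps the span of the fixed simple objects with $\sigma\not\subset\operatorname{supp}A$ onto the span of those that lie in $\Sigma_{\chi,\theta}(\tau)$. In particular, the nondegenerate members of $\Sigma_{\chi,\theta}(\sigma)$ form a basis of $eV^{\rm gen}(\sigma)$.

## 7. Proof of Theorem B

We use two known results.

- **Deligne–Lusztig** [DL, Theorem 10.7]. Suppose $G$ has connected centre. Its generic irreducible characters $\rho_{\mathbf x}$ are indexed by the geometric conjugacy classes $\mathbf x$ of pairs $(T',\theta')$. The character $\rho_{\mathbf x}$ is a linear combination of the $R_{T'}^G(\theta')$ with $(T',\theta')\in\mathbf x$. It is the generic part of each corresponding $\varepsilon_G\varepsilon_{T'}R^G_{T'}(\theta')$.
- **Lusztig, Shoji** ([Lu], [Sh]; see [GRV] for another proof). Let $\mathcal L'$ be the Kummer sheaf attached to $(T',\theta')$. The Grothendieck–Springer complex $g\mapsto\int_{B'\ni g}\mathcal L'(g)$ has a Weil structure whose trace function is $R^G_{T'}(\theta')$.

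**Proposition 12.** *The $\theta$-part of $V_G^{\rm gen}$ is $\gamma_G(\theta)$.*

*Proof.* Let $\chi$ be nondegenerate. Only the open orbit in $X$ supports an $(H,\mathcal L)$-equivariant sheaf, so each copy of $X$ carries exactly one equivariant simple perverse sheaf. As in Lemma 7, this sheaf is not $s$-constant for any $s$. By Lemma 2, $\mathcal A$ has exactly one equivariant simple object, and it is nondegenerate. Being unique, it is fixed. Therefore

$$\dim e_{\chi,\theta}V_G^{\rm gen}=1.$$

*Connected centre.* In this case all nondegenerate rational $\chi$ are conjugate. By Proposition 11(a), the $\theta$-part of $V_G^{\rm gen}$ is then irreducible and generic, say $\rho_{\mathbf x}$. The central idempotent of $\rho_{\mathbf x}$ acts nontrivially on $V_{w,\theta}$. So convolution with $R_{T'}^G(\theta'^{-1})$ acts nontrivially for some $(T',\theta')\in\mathbf x$.

Let $\mathcal L_T$ and $\mathcal L'$ be the Kummer sheaves of $\theta^{-1}$ and $\theta'^{-1}$. By Lemma 9, $V_{w,\theta}$ is spanned by $(T,\mathcal L_T)$-equivariant objects. By the same lemma, some component $K$ of such an object satisfies

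$$\int_{B'}\int_{b\in B'}\mathcal L'(b)\,K(b^{-1}x)\ne0$$

for some $x\in X$.

Given $B'$, choose a maximal torus contained in $B'$ and in the Borel subgroup defined by $x$. Under left multiplication of $b$ by this torus, the integrand is equivariant with respect to $\mathcal L'\otimes(v\mathcal L_T)^{-1}$ for some $v\in W$. The inner integral vanishes unless this sheaf is trivial. So $\mathcal L'$ and $\mathcal L_T$ are $W$-conjugate, which means that $(T_w,\theta)\in\mathbf x$ [DL, §5]. Hence $\rho_{\mathbf x}=\gamma_G(\theta)$.

*General centre.* Embed $G$ in a split group $\tilde G$ with connected centre and the same derived group. The proof of Lemma 10 applies with $Y=\tilde G/G$, and the fibre over $1$ is the glued category of $G$. By Lang's theorem, $\tilde T_w(\mathbb F_q)$ permutes the rational fibres transitively, with stabilizer $T_w(\mathbb F_q)$.

So for any extension $\tilde\theta$ of $\theta$, the $\theta$-part of $V_G^{\rm gen}$ is the restriction of $\gamma_{\tilde G}(\tilde\theta)$. The character $R^{\tilde G}_{\tilde T_w}(\tilde\theta)$ restricts to $R^G_{T_w}(\theta)$. By Clifford theory, the constituents of the restriction of an irreducible representation are generic exactly when that representation is generic. So $\gamma_{\tilde G}(\tilde\theta)$ restricts to $\gamma_G(\theta)$. ∎

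**Proof of Theorem B.** Finite-dimensionality is part of Proposition 11. By part (a) of that proposition, every irreducible constituent of $V_w$ is detected by some $e_{\chi,\theta}$. So exactness of a complex built from subquotients of $V_w$ can be checked after applying these idempotents.

For a stable face $\sigma$, let $N_\sigma\subset V_w$ be the span of the fixed simple objects with $\sigma\not\subset\operatorname{supp}A$. By the remark after Proposition 11, $e_{\chi,\theta}(V_w/N_\sigma)$ has the basis

$$\{A\in\Sigma_{\chi,\theta}(W):\sigma\subset\operatorname{supp}A\}.\tag{9}$$

By Lemma 2, restriction is a bijection from the simple objects of $\mathcal A$ whose support contains $\sigma$ to the nondegenerate simple objects of $\mathcal A_\sigma$. This bijection respects Frobenius and equivariance. So restriction gives a surjection $V_w/N_\sigma\to V^{\rm gen}(\sigma)$ that is bijective on each $e_{\chi,\theta}$-part, and is therefore an isomorphism. Lemma 10 and Proposition 12 now give

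$$(V_w/N_\sigma)_\theta\cong\mathrm{Ind}_P^G\gamma_L(\theta).\tag{10}$$

If $\sigma\subset\tau$, then $N_\sigma\subset N_\tau$. Orient the cones in $\mathfrak a^w$, giving the open ones a common orientation, and let $d(\sigma)$ be the codimension in $\mathfrak a^w$. The quotient maps, multiplied by incidence signs, form a complex

$$0\to V_w\to\bigoplus_{d(\sigma)=0}V_w/N_\sigma\to\bigoplus_{d(\sigma)=1}V_w/N_\sigma\to\cdots\to V_w/N_W\to0.\tag{11}$$

Apply $e_{\chi,\theta}$. By (9), the result is a direct sum of complexes indexed by $A\in\Sigma_{\chi,\theta}(W)$. The summand for $A$ is the cellular Borel–Moore chain complex of $\Omega(A)\cap\mathfrak a^w$, augmented by its fundamental class.

The set $\Omega(A)\cap\mathfrak a^w$ is nonempty, open and convex in $\mathfrak a^w$. Its Borel–Moore homology is therefore spanned by the fundamental class, and each summand is exact. Hence (11) is exact. Taking $\theta$-parts and using (10) proves the theorem. ∎

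**Proof of Corollary C.** (1) Let $\theta$ be nonsingular, and embed each $L$ in a group with connected centre. Any extension of $\theta$ is then in general position [DL, Proposition 5.16], and its Deligne–Lusztig character is, up to sign, irreducible and generic. So $\gamma_L(\theta)=\varepsilon_L\varepsilon_{T_w}R_{T_w}^L(\theta)$. By transitivity of induction, every term $\mathrm{Ind}_P^G\gamma_L(\theta)$ equals $\varepsilon_G\varepsilon_{T_w}R^G_{T_w}(\theta)$. Finally, $\sum_P(-1)^{d(P)}=1$.

(2) If $w$ is elliptic, the only rational parabolic subgroup containing $T_w$ is $G$.

(3) Necessity is Proposition 11(a). Conversely, suppose that $\rho$ contains $\psi\circ\chi$, and let $I$ index the nonzero coefficients of $\chi$. Then $\rho\subset\mathrm{Ind}_{P_I}^G\pi$ for a generic irreducible representation $\pi$ of $L_I(\mathbb F_q)$. This $\pi$ occurs in $\gamma_{L_I}(\theta)$ for some $w\in W_I$ and some $\theta$. By (10), $\rho$ occurs in a quotient of $V_w$. If $\rho$ is cuspidal, then necessarily $I=S$. ∎

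## 8. Examples

For $SL_2$, Theorem B gives $\dim V_w=q^2$ for both elements of $W$. This agrees with the equivalence $\mathcal A\cong\mathrm{Perv}(\mathbb A^2)$.

For $SL_3$, let $\rho$ be the unipotent representation of dimension $q^2+q$. For each $w$, the degrees of the characters $\varepsilon_G\varepsilon_{T_w}R^G_{T_w}(\theta)$ add up to $(q^2-1)(q^3-1)$. For each nontrivial singular $\theta$, Theorem B shows that $\dim V_{w,\theta}$ exceeds the corresponding degree by $q^2+q+1$. This gives the following table.

| Order of $w$ | Nontrivial singular $\theta$ | $V_{w,1}$ | $\dim V_w$ |
|---|---|---|---|
| 1 | $3(q-2)$ | $\mathrm{St}+6\rho+6\cdot\mathbf 1$ | $q(q^2+1)^2$ |
| 2 | $q-2$ | $\mathrm{St}+2\rho$ | $q(q^4+1)$ |
| 3 | $0$ | $\mathrm{St}$ | $q(q^4-q^2+1)$ |

The last column lists the degrees of the minimal unipotent representations of $D_4(q)$, ${}^2D_4(q)$ and ${}^3D_4(q)$. This is an independent check on the singular terms: the affine closure of $SL_3/U$ is the quadric cone that carries the Schrödinger model of the minimal representation of $D_4$.
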